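\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
 \newtheorem{theorem}{Theorem}[section]
 \newtheorem{proposition}[theorem]{Proposition}
 \newtheorem{lemma}[theorem]{Lemma}
 \newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
 \newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
 \newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}
\title[Rationality of moduli spaces of hypersurfaces]{Rationality of moduli spaces of hypersurfaces of at least logarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space $H(d,n)$ of hypersurfaces of degree $d$ in $\PP^{n-1}$, $n\ge 4$, is rational over $\QQ$ whenever $d$ is prime to $n$ and $d\ge C\log n$, where $C$ is an absolute constant. This establishes the rationality conjecture for these spaces for almost all coprime pairs $(d,n)$.
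\end{abstract}

\maketitle

\section{Introduction}\label{sIntro}

Let $H(d,n):=\PP(\Sym^d(\CC^n)^{\vee})/\PGL_n(\CC)$ be the moduli space of hypersurfaces of degree $d$ in $\PP^{n-1}$. It is conjectured that $H(d,n)$ is rational for all $d$ and $n$; see \cite[p.~162]{Dol} and the introduction of \cite{Boe}. Leaving aside the trivial degrees $d\le 2$, the results in the literature known to us are the following.

\begin{itemize}
\item
$H(d,2)$ is rational for every $d$ (\cite{Kat84}, \cite{BK}).
\item
$H(d,3)$ is rational with at most $15$ exceptions, the largest being $d=48$. This is the theorem of B\"ohning, Graf von Bothmer and Kr\"oker \cite{BvBK}, which builds on \cite{Shep}, \cite{Kat89}, \cite{Kat96} and \cite{BvB}.
\item
$H(3,4)$ is rational, by the classical invariant theory of cubic surfaces.
\item
$H(d,n)$ is \emph{stably} rational if $d$ is prime to $n$, because $\mathrm{SL}_n$ is a special group (see for instance \cite{LS}).
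\end{itemize}

The proofs for plane curves rely on particular covariants or bilinear maps for $\mathrm{SL}_3$, and in \cite{BvB} and \cite{BvBK} their non-degeneracy is verified by computer. Here we give a construction that works in all dimensions at once and needs no computer. Our main Theorem \ref{tMain} says that
\[
H(d,n)\ \text{ is rational if }\ n\ge 4,\quad \gcd(d,n)=1,\quad d\ge 20000\,\log n ,
\]
where $\log$ is the natural logarithm. We have not tried to optimize the constant. The theorem covers all but $O(N\log N)$ of the coprime pairs with $d,n\le N$, and hence a proportion $6/\pi^2$ of all pairs. Since the degree may be far smaller than the dimension, and may be odd or even, it applies to Fano hypersurfaces as well as to those of general type. It says nothing about pairs with $\gcd(d,n)>1$, nor about the $15$ degrees left open in the plane.

\

In Section \ref{sCovariants} we set up a version of the \emph{method of covariants} of Shepherd-Barron \cite{Shep}. As in \cite{Shep} and \cite{BvB}, we use a covariant that becomes linear along the forms divisible by a high power of one variable $x$. Our covariant takes its values in the linear forms, so that the $n$-dimensional space of multiples of $x^{d-1}$ is already large enough.

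\

In Section \ref{sSymbolic} we obtain such covariants from block designs by the \emph{symbolic method}. Linearity does not come from a bound on weights, but from the requirement that any two symbols share three brackets. The main difficulty is to show that the covariant is non-degenerate, or even non-zero. As in \cite{BvB} and \cite{BvBK} we evaluate it on a sum of powers of linear forms. The result is a sum over all permutations of the symbols, and we arrange that exactly one of its terms is non-zero.

\

In Section \ref{sConstruction} we construct the designs. The linear forms are placed so that their collinear triples encode a graph without automorphisms, and $O(\log n)$ random blocks suffice to recognize this graph. This is the source of the logarithm.

\

In Section \ref{sApplications} we deduce the main theorem and some consequences. We also show that for odd $d$ no design of our kind can lower the bound on $d$ by more than a factor of order $\log\log n$.

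\section{The Method of Covariants: Linear Forms as Values}\label{sCovariants}

All varieties, groups and maps are defined over $\QQ$, and statements about stabilizers refer to geometric points. For an action of $K$ on $X$ we write $X/K$ for any model of the field $\QQ(X)^K$, and $\sim$ denotes birational equivalence over $\QQ$.

Let $E$ be the space of linear forms in $n$ variables, and put
\[
V:=\Sym^dE,\qquad G:=\GL(E).
\]
Since $G$ contains the homotheties, $H(d,n)\sim V/G$.

A group is \emph{special} \cite{Se} if its torsors over all fields are trivial. The groups $\GL_m$ and $\mathbb{G}_a$ are special, and so is any extension of special groups. We need the following standard variant of the no-name lemma of \cite{BK}. It allows extensions of modules that do not split.

\begin{lemma}\label{lSpecial}
Let $K$ be a special linear algebraic group which is rational as a variety, and let $\pi\colon R\to R'$ be a surjection of $K$-modules. If $K$ acts generically freely on $R'$ and $\dim\ker\pi\ge\dim K$, then $R/K$ is rational.
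\end{lemma}

\begin{proof}
A dense open subset of $R'$ is a $K$-torsor over its quotient, and this torsor has a rational section. So there is a locally closed subvariety $S\subset R'$ such that the action map $K\times S\to R'$ is an open immersion. Then $K\times\pi^{-1}(S)\to R$ is an open immersion too. Put $r:=\dim\ker\pi$. A linear splitting of $\pi$ gives $\pi^{-1}(S)\cong S\times\Aff^r$, and therefore
\[
R/K\sim S\times\Aff^r\sim S\times K\times\Aff^{r-\dim K}\sim R'\times\Aff^{r-\dim K}.\qedhere
\]
\end{proof}

\begin{definition}\label{dCovariant}
A \emph{linear covariant} of degree $e$ and weight $k$ is a homogeneous polynomial map $\varphi\colon V\to E$ of degree $e$ such that
\[
\varphi(gf)=\det(g)^k\,g\varphi(f)\qquad (g\in G,\ f\in V).
\]
We write $D_f\varphi\colon V\to E$ for its differential at $f$.
\end{definition}

If $\varphi\neq0$, then taking for $g$ a homothety gives
\begin{equation}\label{eDegree}
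ed=kn+1 .
\end{equation}
So non-zero linear covariants can exist only if $d$ is prime to $n$.

\begin{theorem}\label{tCriterion}
Let $n\ge4$ and $d\ge5$. Let $\varphi$ be a linear covariant, let $x\in E$ be non-zero, and put $L:=x^{d-1}E\subset V$. Assume:
\begin{itemize}
\item[(a)] $\varphi(f+u)=\varphi(f)+D_f\varphi(u)$ for all $f\in V$ and $u\in L$.
\item[(b)] For some $f\in V$ the map $D_f\varphi|_L\colon L\to E$ is bijective.
\end{itemize}
Then $H(d,n)$ is rational over $\QQ$.
\end{theorem}

\begin{proof}
Let $P\subset G$ be the stabilizer of the line $\langle x\rangle$. For $g\in P$ define $t(g)$ by $gx=t(g)x$. The subspace $L$ is $P$-stable.

\emph{Step 1: reduction to a $P$-module.} By (b), $\varphi\neq0$. The open set $V^0:=\{\varphi\neq0\}$ maps equivariantly to $\PP(E)=G/P$, with fibre
\[
Z:=\{f\in V^0\mid \varphi(f)\in\langle x\rangle\}.
\]
Hence $V^0\cong G\times^PZ$. Since $V^0$ is smooth and irreducible and $P$ is connected, $Z$ is smooth and irreducible, and $V/G\sim Z/P$.

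By (a), the linear map $D_f\varphi|_L$ depends only on the class of $f$ in $V/L$. By (b) it is bijective on a non-empty open set $U\subset V/L$, which is $P$-stable. Using (a) again, we see that
\[
f\longmapsto (f\bmod L,\ \varphi(f))
\]
is an isomorphism from the preimage of $U$ in $V$ onto $U\times E$. It identifies the part of $Z$ lying over $U$ with $U\times(\langle x\rangle\setminus\{0\})$. Thus $Z$ is $P$-equivariantly birational to the $P$-module
\[
R:=V/L\oplus\langle x\rangle ,
\]
where $g\in P$ acts on the last summand by $\det(g)^k\,t(g)$. It remains to prove that $R/P$ is rational.

\emph{Step 2: the group.} By \eqref{eDegree}, the group $\mu_d$ of scalar matrices of order dividing $d$ acts trivially on $R$. Put $K:=P/\mu_d$, and let $P_1\cong\GL_{n-1}\ltimes\mathbb{G}_a^{n-1}$ be the stabilizer of the vector $x$. The homomorphism $g\mapsto (t(g)^{-1}g,\ t(g)^d)$ induces an isomorphism
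\[
K\cong P_1\times\mathbb{G}_m .
\]
So $K$ is special and rational, of dimension $n(n-1)+1$.

\emph{Step 3: a generically free quotient.} Put $R':=V/x^2\,\Sym^{d-2}E$, which is a quotient of $R$. Choose a complement $E'$ of $\langle x\rangle$ in $E$. The elements of $R'$ can be written as $f_0+xf_1$ with $f_0\in\Sym^dE'$ and $f_1\in\Sym^{d-1}E'$. An element $g\in P$ has the form
\[
gx=tx,\qquad gy=hy+\xi(y)x\quad(y\in E'),
\]
with $h\in\GL(E')$ and $\xi\in(E')^{\vee}$. Let $\partial_\xi$ be the derivation of $\Sym\,E'$ extending $\xi$. Then in $R'$
\[
g(f_0+xf_1)=hf_0+x\cdot h\,(tf_1+\partial_\xi f_0).
\]
Suppose that $g$ fixes a general element $f_0+xf_1$. A general hypersurface of degree $d\ge5$ in $n-1\ge3$ variables has no non-trivial projective automorphism (\cite{MM}, \cite{Poo}). Hence $h$ is a scalar $\zeta$ with $\zeta^d=1$, and
\[
(t-\zeta)f_1+\partial_\xi f_0=0 .
\]
The $n-1$ partial derivatives of $f_0$ together with $f_1$ are linearly independent. So $t=\zeta$ and $\xi=0$, that is, $g\in\mu_d$. This shows that $K$ acts generically freely on $R'$.

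Finally, since $d\ge5$, the kernel of $R\to R'$ has dimension
\begin{align*}
1+\sum_{j=2}^{d-2}\dim\Sym^{d-j}E'&\ge 1+\dim\Sym^2E'+\dim\Sym^3E'\\
&=1+\binom n2+\binom{n+1}3\ \ge\ 1+n(n-1).
\end{align*}
By Lemma \ref{lSpecial}, $R/K$ is rational.
\end{proof}

\section{The Symbolic Method: Designs}\label{sSymbolic}

In the symbolic method (see \cite{GY}) a covariant is written as a product of determinants, called brackets, in auxiliary linear forms, called symbols. We record which symbols enter which bracket by a family of sets. Descriptions of this kind are also used in \cite{BI} to study the degrees of invariants.

\begin{definition}\label{dDesign}
A \emph{design} of type $(d,n)$ consists of a finite set $I$, a distinguished element $0\in I$, and a sequence $B_1,\dots,B_k$ of $n$-element subsets of $I$, called \emph{blocks}, such that:
\begin{itemize}
\item[(D1)] the element $0$ lies in exactly $d-1$ blocks, and every other element lies in exactly $d$ blocks;
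\item[(D2)] any two distinct elements lie together in at least three blocks.
\end{itemize}
Blocks may be repeated and are counted with multiplicity. We put $e:=|I|$.
\end{definition}

Fix a total order on $I$ and a basis of $E$. For linear forms $(l_a)_{a\in I}$ and an $n$-element subset $B\subset I$, let $[\,l_a : a\in B\,]$ be the determinant of the $l_a$ with $a\in B$, taken in increasing order. To a design we attach the map
\[
F\colon E^I\to E,\qquad F\bigl((l_a)_{a\in I}\bigr):=\Bigl(\prod_{j=1}^k[\,l_a : a\in B_j\,]\Bigr)\cdot l_0 .
\]
By (D1) it is homogeneous of degree $d$ in each $l_a$. So there is a unique multilinear map $\widetilde F\colon V^I\to E$ with
\[
\widetilde F\bigl((l_a^d)_{a\in I}\bigr)=F\bigl((l_a)_{a\in I}\bigr).
\]
The \emph{covariant of the design} is
\[
\varphi(f):=\widetilde F(f,\dots,f).
\]
It is a linear covariant of degree $e$ and weight $k$, which may well be zero.

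\begin{lemma}\label{lLinear}
The covariant of a design satisfies condition {\rm(a)} of Theorem \ref{tCriterion} for every non-zero $x\in E$.
\end{lemma}

\begin{proof}
It suffices to show that $\widetilde F$ vanishes whenever two of its arguments lie in $L$. Let these be $x^{d-1}y$ and $x^{d-1}y'$, in the positions $a\neq b$. Since $d$-th powers span $V$, we may assume that all other arguments are $d$-th powers $l_c^d$. The value of $\widetilde F$ is then $d^{-2}$ times the coefficient of $ss'$ in the polynomial obtained from $F$ by substituting
\[
l_a=x+sy,\qquad l_b=x+s'y' .
\]
A bracket containing both $a$ and $b$ vanishes for $s=s'=0$. By (D2) there are at least three such brackets. So the polynomial lies in the ideal $(s,s')^3$, and the coefficient of $ss'$ is zero.
\end{proof}

Condition (b) is harder, because the terms of $\varphi$ come with signs and may cancel. The next definition rules this out.

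\begin{definition}\label{dRigid}
A design is \emph{rigid} if there are linear forms $v_a\in E$, $a\in I\setminus\{0\}$, with the following properties, where $v_0=l$ is a variable linear form:
\begin{itemize}
\item[(R1)] the polynomial $\lambda(l):=\prod_{j=1}^k[\,v_a : a\in B_j\,]$ is not zero;
\item[(R2)] for every permutation $\sigma\neq\mathrm{id}$ of $I$ there is a $j$ such that $[\,v_a : a\in\sigma(B_j)\,]$ vanishes identically in $l$.
\end{itemize}
\end{definition}

\begin{proposition}\label{pRigid}
Let $n\ge4$ and $d\ge5$. If a rigid design of type $(d,n)$ exists, then $H(d,n)$ is rational over $\QQ$.
\end{proposition}

\begin{proof}
Let $\varphi$ be the covariant of the design, and put
\[
f:=\sum_{a\in I\setminus\{0\}}v_a^d .
\]
By multilinearity of $\widetilde F$,
\[
D_f\varphi(l^d)=\sum_{\sigma}F\bigl((v_{\sigma(a)})_{a\in I}\bigr),
\]
where $\sigma$ runs over all maps $I\to I$ that take the value $0$ exactly once. If $\sigma$ is not injective, then by (D2) some bracket has two equal entries, and the term vanishes. If $\sigma$ is a permutation other than the identity, the term vanishes by (R2). Hence
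\begin{equation}\label{eEuler}
D_f\varphi(l^d)=\lambda(l)\,l\qquad\text{for all } l\in E .
\end{equation}
By (D1) and (R1), $\lambda$ is a non-zero homogeneous polynomial of degree $d-1$. Choose $x\in E$ with $\lambda(x)\neq0$. Differentiating \eqref{eEuler} at $l=x$ in the direction $y$ gives
\[
d\cdot D_f\varphi(x^{d-1}y)=\lambda(x)\,y+D_x\lambda(y)\,x .
\]
The right-hand side is a linear endomorphism of $E$ in the variable $y$. It multiplies $x$ by $d\lambda(x)$ and acts on $E/\langle x\rangle$ as multiplication by $\lambda(x)$. So it is bijective, which is condition (b) of Theorem \ref{tCriterion}. Condition (a) holds by Lemma \ref{lLinear}.
\end{proof}

\section{Rigid Designs: Construction}\label{sConstruction}

Throughout this section we assume
\begin{equation}\label{eHyp}
n\ge4,\qquad\gcd(d,n)=1,\qquad d\ge20000\,\log n .
\end{equation}
We first fix the number of symbols. Choose an \emph{odd} integer $e$ with
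\begin{equation}\label{eChoice}
ed\equiv1\pmod n,\qquad 4n<e<6n,\qquad e\ge19 .
\end{equation}
This is possible. If $n$ is even, every solution of the congruence is odd, and if $n$ is odd, any $2n$ consecutive integers contain an odd solution. So there is an odd solution between $4n+1$ and $6n-1$. For $n\ge5$ it is at least $21$, and for $n=4$ one of $19$ and $21$ will do. Define $k$ and $m$ by
\[
ed=kn+1,\qquad e=2m+3 .
\]
Then \eqref{eChoice} gives
\begin{equation}\label{eBounds}
k\ge4d,\qquad m\ge8,\qquad 2n\le m+1\le 3n-1 .
\end{equation}

Let $\Gamma$ be the following graph on the vertices $0,1,\dots,m$. The vertex $0$ is isolated. The vertices $1,\dots,m$ form a cycle in this order, and there are two further edges $\{1,3\}$ and $\{4,7\}$. Let $I$ be the set of all vertices and all edges of $\Gamma$, with the vertex $0$ as distinguished element. Then $|I|=(m+1)+(m+2)=e$.

We call a three-element subset of $I$ a \emph{line} if it consists of an edge and its two endpoints. Two distinct elements of $I$ lie on at most one line.

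\begin{lemma}\label{lAsymmetric}
A permutation of $I$ that maps lines to lines is the identity.
\end{lemma}

\begin{proof}
Such a permutation permutes the lines, so it preserves the number of lines through an element. This number is $0$ for the vertex $0$, it is $1$ for an edge, and it is at least $2$ for the vertices $1,\dots,m$. Hence the permutation is induced by an automorphism of $\Gamma$ fixing $0$.

The vertices of degree three are $1,3,4,7$. As $m\ge8$, the subgraph induced on them is the path $1$--$3$--$4$--$7$. The vertices $1$ and $3$ have a common neighbour, whereas $4$ and $7$ have none. So the automorphism cannot reverse the path, and it fixes $1,3,4,7$. It then fixes the remaining neighbour $2$ of $3$ and the remaining neighbour $5$ of $4$. Continuing along the cycle, it fixes $6,8,9,\dots,m$ in turn.
\end{proof}

We say that an edge is \emph{incident} with its two endpoints, and that a vertex is incident with itself only. Each vertex is incident with at most four elements of $I$. A subset $A\subset I$ is \emph{matchable} if there is an injective map from $A$ to the vertices which sends each element to a vertex incident with it. A \emph{transversal} is a matchable set with exactly $n$ elements. All our blocks will be transversals.

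\begin{lemma}\label{lMatchable}
\leavevmode
\begin{enumerate}
\item Every three-element subset of $I$ that is not a line is matchable.
\item Every matchable set with at most $n$ elements is contained in a transversal.
\item There are linear forms $v_a\in E$, $a\in I$, such that every transversal gives a basis of $E$, and every line gives a linearly dependent triple.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Two distinct elements of $I$ are together incident with at least two vertices. If three distinct elements are together incident with only two vertices, they form a line. Now apply Hall's marriage theorem.

(2) Let $A$ be matchable with $|A|<n$, and fix a matching. Since $m+1\ge n$, some vertex $i$ is not in its image. Then $i\notin A$, because a vertex can only be matched with itself. So $A\cup\{i\}$ is a larger matchable set, and we repeat the argument.

(3) Choose $v_i\in E$ for each vertex $i$, and for each edge $a=\{i,j\}$ put
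\[
v_a:=\alpha_av_i+\beta_av_j\qquad(\alpha_a,\beta_a\in\QQ).
\]
Then lines give dependent triples. For a transversal $B$, the bracket $[\,v_a : a\in B\,]$ is a polynomial in the $v_i$, $\alpha_a$ and $\beta_a$. It is not the zero polynomial. Indeed, taking each $(\alpha_a,\beta_a)$ to be $(1,0)$ or $(0,1)$ according to a matching of $B$ turns it, up to sign, into the determinant of the forms attached to $n$ distinct vertices. Since $\QQ$ is infinite, we can make these finitely many polynomials non-zero simultaneously.
\end{proof}

The next lemma is the only place where the size of $d$ is seriously used. Its proof is the usual probabilistic argument for covering families, compare \cite{KS}.

\begin{lemma}\label{lCovering}
There are transversals $B_1,\dots,B_{d-1}$ such that every three-element subset of $I$ that is not a line is contained in one of them.
\end{lemma}

\begin{proof}
We produce a random transversal as follows. Choose $n$ of the $m+1$ vertices uniformly at random. Let each chosen vertex pick one of the elements incident with it, uniformly and independently. The set of picked elements has at most $n$ elements. It is matchable, since we can send each element to one of the vertices that picked it. Extend it to a transversal by Lemma \ref{lMatchable}(2).

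Let $T$ be a three-element subset that is not a line. By Lemma \ref{lMatchable}(1) we can fix a matching of $T$ with three distinct vertices. By \eqref{eBounds} and $n\ge4$, the probability that all three vertices are chosen is
\[
\frac{n(n-1)(n-2)}{(m+1)m(m-1)}\ \ge\ \frac{n}{3n-1}\cdot\frac{n-1}{3n-3}\cdot\frac{n-2}{3n-2}\ \ge\ \frac13\cdot\frac13\cdot\frac15=\frac1{45}.
\]
If they are chosen, then with probability at least $4^{-3}$ each of them picks the element of $T$ matched with it. So the random transversal contains $T$ with probability at least $1/2880$.

Now take $d-1$ independent random transversals. By \eqref{eHyp} we have $d-1\ge 6\cdot2880\,\log n$. Thus the probability that none of them contains $T$ is at most
\[
\exp\bigl(-(d-1)/2880\bigr)\le n^{-6}.
\]
The number of three-element subsets of $I$ is less than $(6n)^3/6=36n^3$, and $36n^3<n^6$. So with positive probability every $T$ is covered.
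\end{proof}

These blocks do not yet satisfy (D1). We correct this by adding further blocks.

\begin{lemma}\label{lCompletion}
Any sequence $B_1,\dots,B_{d-1}$ of transversals extends to a sequence $B_1,\dots,B_k$ of transversals satisfying {\rm(D1)}.
\end{lemma}

\begin{proof}
Let $c(a)\le d-1$ be the number of the given transversals that contain $a$. Put
\[
r(0):=d-1-c(0),\qquad r(a):=d-c(a)\quad(a\neq0),\qquad k':=k-(d-1).
\]
Then $0\le r(a)\le d$ for all $a$, and $k'>3d$ by \eqref{eBounds}. Moreover
\[
\sum_{a\in I}r(a)=ed-1-(d-1)n=k'n .
\]

Assign to each element of $I$ an incident vertex, its \emph{owner}, as follows. A vertex owns itself. Each vertex of the cycle owns the edge leading to the next vertex of the cycle. The edges $\{1,3\}$ and $\{4,7\}$ are owned by $1$ and $4$ respectively. No vertex owns more than three elements.

Write down a list of length $k'n$ in which each $a$ occurs $r(a)$ times, and in which the entries with the same owner are consecutive. Each owner then accounts for at most $3d$ consecutive entries. Divide the list into $k'$ piles according to the position modulo $k'$. Every pile has $n$ entries. Two entries of the same pile are at least $k'>3d$ positions apart, so they have different owners. Hence each pile consists of $n$ distinct elements and is matchable, that is, it is a transversal. We take the piles as $B_d,\dots,B_k$.
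\end{proof}

\begin{proposition}\label{pExistence}
Under the assumptions \eqref{eHyp} there is a rigid design of type $(d,n)$ with fewer than $6n$ elements.
\end{proposition}

\begin{proof}
Take $B_1,\dots,B_{d-1}$ from Lemma \ref{lCovering} and extend them by Lemma \ref{lCompletion}. Then (D1) holds.

To check (D2), let $a\neq b$ be elements of $I$. There are at least $e-3$ further elements $c$ such that $\{a,b,c\}$ is not a line. Each of them lies in a block together with $a$ and $b$, and one such block accounts for at most $n-2$ of them. So the number of blocks containing $a$ and $b$ is at least
\[
\frac{e-3}{n-2}\ge\frac{4n-2}{n-2}>4 .
\]

Now take the linear forms $v_a$ of Lemma \ref{lMatchable}(3), and replace $v_0$ by a variable $l$. All blocks are transversals, so $\lambda(l)$ is non-zero at the original value of $v_0$. This proves (R1).

Since $0$ lies on no line, the three forms on any line are linearly dependent whatever $l$ is. Let $\sigma$ be a permutation of $I$ such that none of the brackets $[\,v_a : a\in\sigma(B_j)\,]$ vanishes identically. Then no $\sigma(B_j)$ contains a line. In other words, if $T$ is a line, then $\sigma^{-1}(T)$ is contained in no block. By the choice of $B_1,\dots,B_{d-1}$, this forces $\sigma^{-1}(T)$ to be a line. So $\sigma=\mathrm{id}$ by Lemma \ref{lAsymmetric}, which proves (R2).
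\end{proof}

\section{Applications to Moduli of Hypersurfaces}\label{sApplications}

Table \ref{tResults} places the outcome next to the earlier results. Since \eqref{eHyp} implies $d\ge5$, Propositions \ref{pRigid} and \ref{pExistence} together prove our main theorem.

\begin{table}[ht]
\begin{tabular}{|l||l|}\hline
Range of $(d,n)$ & Result and reference \\ \hline\hline
$d\le2$ & rational (trivial) \\ \hline
$n=2$ & rational, \cite{Kat84}, \cite{BK} \\ \hline
$n=3$, all but $15$ degrees & rational, \cite{BvBK} and references there \\ \hline
$n=4$, $d=3$ & rational (classical) \\ \hline
$\gcd(d,n)=1$ & stably rational, see \cite{LS} \\ \hline
$n\ge4$, $\gcd(d,n)=1$, $d\ge20000\log n$ & rational, Theorem \ref{tMain} \\ \hline
\end{tabular}
\medskip
\caption{Rationality results for $H(d,n)$}\label{tResults}
\end{table}

\begin{theorem}\label{tMain}
Let $n\ge4$, and let $d$ be an integer prime to $n$ with $d\ge20000\,\log n$. Then the moduli space $H(d,n)$ of hypersurfaces of degree $d$ in $\PP^{n-1}$ is rational over $\QQ$, and hence over every field of characteristic zero.
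\end{theorem}

\begin{corollary}\label{cDensity}
The number of coprime pairs $(d,n)$ with $d,n\le N$ for which $H(d,n)$ is not rational is $O(N\log N)$. In particular, the set of all pairs $(d,n)$ for which $H(d,n)$ is rational has lower density at least $6/\pi^2$.
\end{corollary}

\begin{proof}
A coprime pair with $d,n\le N$ that is not covered by Theorem \ref{tMain} has $n\le3$ or $d<20000\log N$. The coprime pairs have density $6/\pi^2$.
\end{proof}

The two families next to the Calabi--Yau case $d=n$ satisfy the coprimality condition automatically.

\begin{corollary}\label{cIndexOne}
For all sufficiently large $n$, the moduli space $H(n-1,n)$ of Fano hypersurfaces of index one and the moduli space $H(n+1,n)$ of hypersurfaces with canonical bundle $\mathcal{O}(1)$ are rational.
\end{corollary}

We end with the limits of the method.

\begin{remark}\label{rLimits}
\leavevmode
\begin{enumerate}
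\item By \eqref{eDegree}, the hypothesis $\gcd(d,n)=1$ cannot be removed from an argument that uses a linear covariant.
\item For odd $d\ge3$, a design with non-zero covariant can exist only if $n\le d^d$. To see this, count the elements sharing a block with a fixed $a\neq0$. By (D2) we get $3(e-1)\le d(n-1)$, so $e\le dn/3$ and $k<d^2/3$. Suppose that two elements other than $0$ lie in exactly the same blocks. Interchanging them multiplies $F$ by $(-1)^d=-1$, so that $\varphi=0$; compare \cite{BI}. Thus the $e-1$ elements other than $0$ determine distinct $d$-element subsets of $\{1,\dots,k\}$, and
\[
n-1\le e-1\le\binom kd<\Bigl(\frac{3k}{d}\Bigr)^d<d^d .
\]
So for odd $d$ every design needs $d$ to be at least of order $\log n/\log\log n$, and Theorem \ref{tMain} is within a factor of order $\log\log n$ of this limit. Hypersurfaces of a fixed odd degree in arbitrarily many variables, cubics for example, will require a different idea.
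\end{enumerate}
\end{remark}

\end{document}
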